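\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{case}{Case}
\newcommand{\age}{{\rm Age}}
\newcommand{\acl}{{\rm acl}}
\newcommand{\crd}{{\rm crd}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\Th}{{\rm Th}}
\newcommand{\aut}{{\rm Aut}}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

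\begin{document}
\title{The Classification of Homogeneous Simple Binary Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Homogeneous Structures}
Since Fra\"iss\'e's work in the 1950s, homogeneous structures have mostly been classified one small language at a time, as in the theorem of Lachlan and Woodrow on graphs \cite{LW}. The great exception is the stable case. There, Lachlan's theory \cite{La84,LS,CL} shows that for every finite relational language the homogeneous structures fall into finitely many families, the members of a family being distinguished by finitely many dimensions. Each of these structures is described by finitely many forbidden substructures \cite{LaICM}, and the theory is effective \cite{KL,CH}. In this paper we prove the corresponding results for simple structures in binary languages.

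\begin{definition}
A countable structure $M$ for a finite relational language is \emph{homogeneous} if every isomorphism between finite substructures is induced by an automorphism. It is \emph{binary} if all relation symbols have arity at most 2. It is \emph{finitely constrained} if there is $K$ such that a finite structure embeds in $M$ whenever all its substructures of size at most $K$ do. An \emph{$n$-graph} is a complete graph with edges coloured in $n$ colours.
\end{definition}

Finite structures count as stable and simple. A \emph{half-graph} of length $n$ for a formula $\varphi$ consists of tuples $a_i,b_i$ ($i<n$) such that $\varphi(a_i,b_j)$ holds iff $i\leq j$. From Lachlan's theory we use the following theorem.

\begin{theorem}[Lachlan--Shelah 1984, \cite{LS}]\label{ThmLS}
For each finite binary language there is a finite bound on Shelah's complete rank ${\rm CR}(p,2)$ of the 1-types of its stable homogeneous structures. In particular, the half-graphs for quantifier-free formulas in two variables have bounded length in these structures.
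\end{theorem}

The unstable simple case was first studied by Aranda, who gave a list of the simple homogeneous 3-graphs \cite{Ar}. For arbitrary binary languages, the following is due to Koponen.

\begin{theorem}[Koponen, \cite{Ko16,Ko17}; see {\cite[Section 2.3]{Ko18}}]\label{ThmKoponen}
Let $M$ be an infinite binary homogeneous structure with simple theory.
\begin{enumerate}
\item $M$ is supersimple, and the $\SU$-rank of an element is at most the number of 2-types over $\varnothing$.
\item $M$ is 1-based: any sets $A,B\subseteq M^{\rm eq}$ are independent over $\acl^{\rm eq}(A)\cap\acl^{\rm eq}(B)$.
\item Forking is trivial: if $A\ind_Cb$ for each $b\in B$, then $A\ind_CB$.
\item If $M$ is primitive, then it is a random structure: the definition of finitely constrained is satisfied with $K=2$.
\end{enumerate}
\end{theorem}

Finite rank and 1-basedness have since been proved in all arities by Baldwin, Freitag and Mutchnik \cite{BFM}. The closest work to ours is \cite{Ko18}, where Koponen describes dividing in the binary case in terms of definable equivalence relations and proves extension properties relative to them. That description does not say which structures occur, or whether there are only countably many. She asks there whether every such structure has a decidable theory, and whether it has the \emph{finite submodel property}, meaning that each true sentence holds in a finite substructure.

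A simple homogeneous binary structure $M$ is built from infinite sets of rank 1, which we call components. Some components are \emph{pure}, that is, they carry no random structure. By prescribing a size $d(I)\in\{1,2,\ldots,\infty\}$ for each of the finitely many orbits of pure components $I$ we obtain a homogeneous substructure $M(d)$, an \emph{envelope} of $M$ (Definition \ref{DefEnvelope}). Our main result is:

\begin{theorem*}
For every finite binary language $L$ there are finitely many simple homogeneous $L$-structures $M_1,\ldots,M_s$ whose envelopes are precisely the simple homogeneous $L$-structures. The list can be computed from $L$.
\end{theorem*}

This applies in particular to $n$-graphs for every $n$. We also answer both of Koponen's questions.

\begin{theorem*}
Every simple homogeneous binary structure is finitely constrained, has a decidable theory, and has the finite submodel property.
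\end{theorem*}

The hypotheses of the classification are sharp. Binary theories without ${\rm SOP}_3$ are simple, by Kaplan, Ramsey and Simon \cite{KRS}, so our theorems cover all binary homogeneous structures without ${\rm SOP}_3$. On the other hand, Henson's uncountably many homogeneous digraphs \cite{He} do not have ${\rm SOP}_4$ (see \cite{Co}), and a single ternary relation already gives uncountably many simple homogeneous structures \cite{KoT}. As in Lachlan's theory, what we prove is that the list is finite and computable. We give no bound on its length, and we write it out only for 3-graphs.

Section \ref{SecGeneral} contains the gluing property of types on which everything else rests. In Section \ref{SecFinite} we prove the second theorem above. Envelopes are constructed in Section \ref{SecEnvelopes}. In Section \ref{SecQuotients} we show that simplicity is a first-order property of binary homogeneous structures, and in Section \ref{SecClassification} we complete the classification. Section \ref{SecThree} gives a short proof of the list for three colours, which turns out to have one more entry than the list in \cite{Ar}.

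\section{General results on binary simple structures}\label{SecGeneral}

Our aim in this section is to show that nonforking extensions of a type can be glued together, in exactly one way, as soon as they agree in pairs.

\begin{notation}
We fix a finite binary language $L$ and let $t$ be the number of complete quantifier-free 2-types in $L$. Unless we say otherwise, $M$ is a simple homogeneous $L$-structure. We work in a monster model of $\Th(M^{\rm eq})$, and $\acl$ means $\acl^{\rm eq}$. Elements of the home sort are called \emph{real}. A \emph{closed set} is the algebraic closure of a finite set, and $X\vee Y=\acl(X\cup Y)$. A strong type over $B$ is a type over $\acl(B)$. By \emph{binarity} we mean that the type of a real tuple is determined by the types of its pairs of entries.
\end{notation}

By $\omega$-categoricity, there are finitely many types in each sort over a closed set, all isolated, and the Independence Theorem holds over closed sets (see \cite[Sections 2.2--2.3]{Ko18} and \cite{Wa}). A \emph{dividing chain} of length $\ell$ is a real element $a$ together with finite real sets $B_0\subseteq\ldots\subseteq B_\ell$ such that each $\tp(a/B_{j+1})$ divides over $B_j$. A theory that is not simple has dividing chains of every length.

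\begin{observation}\label{ObsLattice}
The closed sets form a distributive lattice under $\cap$ and $\vee$. A chain of closed subsets of $\acl(a)$, for a real element $a$, has length at most $t$. For closed sets $X,Y,Z$ we have $X\ind_ZY$ iff $X\cap Y\subseteq Z$.
\end{observation}
\begin{proof}
The rank $\SU(a/X)$ strictly decreases as $X$ increases inside $\acl(a)$, also when $a$ is a tuple. This gives the bound and shows that intersections of closed sets are closed. Let $U=(X\cap Y)\vee(X\cap W)$. By 1-basedness $X\ind_UY$ and $X\ind_UW$, so $X\ind_UYW$ by triviality, and $X\cap(Y\vee W)=U$. The last assertion follows from 1-basedness and $(X\vee Z)\cap(Y\vee Z)=(X\cap Y)\vee Z$.
\end{proof}

The next definition is a version of the coordinatisation used in \cite{Dj,Ko18}.

\begin{definition}
A \emph{coordinate} is a closed set $y$ that has a largest proper closed subset, denoted by $y^-$. We write $\crd(X)$ for the set of coordinates contained in $\acl(X)$. The \emph{level} of $y$ is $|\crd(y)|$. The set $I$ of conjugates of $y$ over $y^-$ is the \emph{component} of $y$, and $y^-$ is the \emph{base} of $I$.
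\end{definition}

By Birkhoff's representation of distributive lattices, $\crd$ identifies the closed sets with the finite downward closed sets of coordinates, turning $\vee$ and $\cap$ into union and intersection. A real element has at most $t$ coordinates, and every coordinate is a coordinate of a real element. If $y^-\subseteq X$ and $y\notin\crd(X)$, then $y\ind_{y^-}X$ and $\crd(X\vee y)=\crd(X)\cup\{y\}$.

Any closed $X\subseteq\acl(a)$ equals $\acl(a)\cap\acl(a')$, where $a'\equiv_Xa$ and $a'\ind_Xa$. We say that the pair $aa'$ \emph{represents} $X$. Thus coordinates and components can be treated as imaginaries, namely as classes of $\varnothing$-definable equivalence relations on a definable set of pairs. This is how we understand their types. There are finitely many orbits of components, and boundedly many components with a given base.

\begin{lemma}\label{LemUnique}
Let $X_1,X_2$ and $Z\subseteq X_1\cap X_2$ be closed, let $C$ be a finite real set, and put $Y=X_1\vee X_2\vee C$. Let $a,a'$ be real tuples, each independent from $Y$ over $Z$. If they have the same type over $X_1$, over $X_2$, and over $C$, then they have the same type over $Y$.
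\end{lemma}
\begin{proof}
Replacing $a'$ by another realisation of its type over $Y$, we may assume that $a'\ind_ZYa$.

We first replace the $X_i$ by real parameters. Choose a real tuple $d_i$ with $X_i\subseteq\acl(d_i)$ and $d_i\ind_{X_i}a$. Since $a\equiv_{X_i}a'$ and $a\ind_{X_i}a'$, the Independence Theorem gives $c_i\ind_{X_i}aa'$ with $c_ia\equiv_{X_i}d_ia\equiv_{X_i}c_ia'$. By extension we may assume $c_1c_2\ind_Yaa'$. Let $D=Cc_1c_2$. Then $Y\subseteq\acl(D)$ and $a\ind_ZD$, and $a\equiv_Da'$ by binarity.

Now apply the Independence Theorem over $Z$ to $\tp(a'/Za)$ and $\tp(a/\acl(D))$. We obtain $a''$ with $aa''\equiv aa'$ and $a''\equiv_{\acl(D)}a$. By binarity, $aa''\equiv_Daa'$. Having the same strong type over $D$ is a $D$-invariant relation. It holds of $a,a''$, and hence of $a,a'$.
\end{proof}

\begin{corollary}\label{CorStrong}
Let $Z\subseteq X$ be closed, $C$ a finite real set, and $e$ an imaginary with $e\ind_ZXC$. Then $\tp(e/XC)$ has a unique extension to $X\vee C$.
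\end{corollary}
\begin{proof}
Choose a real tuple $a$ representing $e$ with $a\ind_{Ze}XC$, so that $a\ind_ZXC$. Given $e'\equiv_{XC}e$, choose $a'$ with $a'e'\equiv_{XC}ae$ and apply Lemma \ref{LemUnique} with $X_1=X_2=X$.
\end{proof}

For a type $q$ of a real tuple over a closed set $Z$, and a closed set $X\supseteq Z$, let $S_q(X)$ be the set of nonforking extensions of $q$ to $X$.

\begin{proposition}\label{PropGlue}
Let $X_1,\ldots,X_n\supseteq Z$ be closed and $s_i\in S_q(X_i)$. If $s_i$ and $s_j$ agree on $X_i\cap X_j$ for all $i,j$, then the $s_i$ have exactly one common extension in $S_q(X_1\vee\ldots\vee X_n)$.
\end{proposition}
\begin{proof}
Uniqueness follows from Lemma \ref{LemUnique} by induction on $n$. For existence, let $s$ be the common extension of $s_1,\ldots,s_{n-1}$ to $X=X_1\vee\ldots\vee X_{n-1}$. The types $s$ and $s_n$ agree on each $X_i\cap X_n$ with $i<n$. By uniqueness they agree on the join of these sets, which is $X\cap X_n$. Since $X$ and $X_n$ are independent over their intersection, the Independence Theorem applies.
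\end{proof}

\begin{corollary}\label{CorPairs}
Let $q$ be the type of a real element over a closed set $Z$, let $B$ be a finite real set, and for $b\in B$ let $p_b$ be a 1-type over $b$. Suppose that for all $b,b'\in B$ the set $q\cup p_b\cup p_{b'}$ has a realisation independent from $bb'$ over $Z$. Then $q\cup\bigcup_{b\in B}p_b$ is consistent.
\end{corollary}
\begin{proof}
By Lemma \ref{LemUnique}, exactly one $s_b\in S_q(Z\vee b)$ extends $p_b$. By hypothesis the $s_b$ agree in pairs, and Proposition \ref{PropGlue} applies.
\end{proof}

\begin{corollary}\label{CorSunflower}
There is a number $N(m)$, computable from $L$ and $m$, with the following property in every simple homogeneous $L$-structure. Let $q$ be the type of a real element over a closed set $Z$. For $i<N(m)$, let $D_i$ be a real set of size at most $m$ and $s_i\in S_q(Z\vee D_i)$. Then some $m$ of the $s_i$ have a common extension that does not fork over $Z$.
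\end{corollary}
\begin{proof}
The sets $\crd(D_i)$ have size at most $tm$. By the sunflower lemma \cite{ER}, for a suitable $N(m)$ there are $mt^m$ indices such that $Y=(Z\vee D_i)\cap(Z\vee D_j)$ is the same for any two of them. By Lemma \ref{LemUnique}, $|S_q(Y)|\leq|S_q(Z\vee D_i)|\leq t^m$. So $m$ of the corresponding types agree on $Y$, and Proposition \ref{PropGlue} applies.
\end{proof}

\section{Constraints and Finite Substructures}\label{SecFinite}

In this section we answer Koponen's two questions.

\subsection{Constraints}
Let $B$ be a finite real set and $p=(p_b:b\in B)$ a family of 1-types, $p_b$ over $b$, with a common restriction to $\varnothing$. For $C\subseteq B$, write $p|C$ for the union of that restriction and the $p_b$ with $b\in C$. If $p|C$ is consistent, it is a complete type over $C$.

\begin{lemma}\label{LemBase}
Suppose that $p|C$ is consistent whenever $|C|\leq t+1$. Then there is $B_0\subseteq B$ of size at most $t$ with the following property. If $q$ is a strong type over $B_0$ and $q\cup p|B_0bb'$ is consistent for all $b,b'\in B$, then $p|B$ is consistent.
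\end{lemma}
\begin{proof}
Start with $B_0=\varnothing$, and add $b$ to $B_0$ whenever $p|B_0b$ forks over $B_0$. The rank of $p|B_0$ drops each time, so this stops after at most $t$ steps. By triviality, every realisation of $p|B_0bb'$ is then independent from $bb'$ over $B_0$. Apply Corollary \ref{CorPairs} with $Z=\acl(B_0)$.
\end{proof}

\begin{theorem}\label{ThmConstraints}
Every simple homogeneous binary structure $M$ is finitely constrained, and its theory is decidable.
\end{theorem}
\begin{proof}
Let $\mu$ bound the number of strong types of real elements over a real set of size at most $t$, and let $K=t+2\mu+1$. Suppose that all substructures of size at most $K$ of a finite structure $B\cup\{x\}$ embed in $M$. By induction on size we may assume $B\subseteq M$. The relations between $x$ and $B$ give a family $p$ such that $p|C$ is consistent whenever $|C|<K$.

Take $B_0$ as in Lemma \ref{LemBase}. If $p|B$ were inconsistent, then for each of the at most $\mu$ strong types $q$ over $B_0$ there would be $b_q,b_q'\in B$ with $q\cup p|B_0b_qb'_q$ inconsistent. The restriction of $p$ to $B_0$ and these elements would be inconsistent, although it involves at most $t+2\mu$ parameters. So $B\cup\{x\}$ embeds in $M$.

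The age of $M$ is therefore recursive, and the usual extension axioms are a recursive axiomatisation of $\Th(M)$.
\end{proof}

\subsection{Random extensions of a type}
Probabilistic constructions that proceed level by level were used in \cite{Dj,Ko09} to prove the finite submodel property under additional independence hypotheses. Proposition \ref{PropGlue} provides the independence that we need.

For each component $I$, with base $Z$, fix a pair representing an element of $I$ and let $q_I$ be its type over $Z$. For closed $Y\supseteq Z$, let $S_I(Y)$ be the set of types over $Y$ of elements of $I\setminus\crd(Y)$. Each of these types is induced by a member of $S_{q_I}(Y)$: take a representing pair that realises $q_I$ and is independent from $Y$ over the coordinate it represents.

Let $q=q_I$ and let $X\supseteq Z$ be closed. We define a random element of $S_q(X)$. List $\crd(X)\setminus\crd(Z)$ so that each coordinate comes after those below it. Suppose that we have chosen $s\in S_q(Y)$, where $Y$ is generated by $Z$ and the coordinates listed before $x$. Since $Y\cap(Z\vee x)=Z\vee x^-$, Proposition \ref{PropGlue} gives a bijection between the extensions of $s$ in $S_q(Y\vee x)$ and the extensions of $s|(Z\vee x^-)$ in $S_q(Z\vee x)$. There are at most $t^4$ of these by Lemma \ref{LemUnique}, because $Z\vee x$ lies in the closure of two real elements. Choose one of them uniformly.

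The probability of a given element of $S_q(X)$ is a product over the coordinates $x$, and the factor for $x$ depends only on the restriction of that element to $Z\vee x^-$. So the distribution does not depend on the list. Put $\gamma=t^{-4}$. If $Y$ is closed and $Z\subseteq Y\subseteq X$, then by listing the coordinates of $Y$ first we see:
\begin{enumerate}
\item[(R1)] Each member of $S_q(Y)$ occurs as the restriction to $Y$ with probability at least $\gamma^{|\crd(Y)|}$. In particular, $|S_I(Y)|\leq\gamma^{-|\crd(Y)|}$.
\item[(R2)] Let $x_1,\ldots,x_n\in\crd(X)\setminus\crd(Y)$ be distinct, with $x_j^-\subseteq Y$. Given the restriction to $Y$, the restrictions to the sets $Y\vee x_j$ are independent, and each takes each of its possible values with probability at least $\gamma$.
\end{enumerate}

\subsection{The finite submodel property}

\begin{proposition}\label{PropRich}
There is a constant $C$ such that for every $k\geq1$ there is a closed set $X$ with at most $C^k$ coordinates and the following property. If $Y\subseteq X$ is closed and has at most $k$ coordinates, and $I$ is a component with base contained in $Y$, then every type in $S_I(Y)$ is realised in $\crd(X)$.
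\end{proposition}
\begin{proof}
Let $n$ be a large integer, $N=(k+1)n$, and $n_0=(\gamma/2)^{2k}n$. Start with $X=\acl(\varnothing)$. For $h=1,\ldots,t$ in turn, and for each component $I$ of level $h$ whose base lies in $X$, perform the following step $N$ times in succession. Choose a random element of $S_{q_I}(X)$, realise it by a pair $c$, and replace $X$ by $X\vee z$, where $z\in I$ is the coordinate represented by $c$.

Each step creates exactly one coordinate. Divide the $N$ coordinates created for $I$ into $k+1$ \emph{blocks} of $n$ consecutive ones. The base of a component of level $h$ involves only coordinates of lower level. So every component with base in the final set $X$ has been treated, and the number of steps is at most $N^{C_1}$ for a constant $C_1$.

We want two statements to hold whenever $J$ is a block for a component $I$, and $Y$ is a closed set with at most $k$ coordinates, none of them in $J$, that contains the base of $I$.
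\begin{enumerate}
\item[(G1)] If $Y$ was created before $J$, then each type in $S_I(Y)$ is realised by at least $\gamma^kn/2$ elements of $J$.
\item[(G2)] Suppose that $z$ was created after $Y$ and $J$, that $z^-\subseteq Y$, and that $p\in S_I(Y\vee z)$. If at least $n_0$ elements of $J$ realise $p|Y$, then a proportion at least $\gamma/2$ of them realise $p$.
\end{enumerate}

For (G1), condition on the process up to the start of $J$. By (R1), each element of $J$ realises a given type in $S_I(Y)$ with probability at least $\gamma^k$, whatever happened earlier. By Chernoff's bound, (G1) fails for the given $Y$ and $J$ with probability at most $\gamma^{-k}\exp(-\gamma^kn/8)$.

For (G2), let $c$ be the pair used to create $z$. Condition on the process before that step, and on $s=\tp(c/Y)$. Consider a complete type $r(v,w)$ over $Y$ which extends $s(w)$ and says that $v\in I\setminus\crd(Y\vee w)$. There are at most $\gamma^{-k-2t}$ such types. Let $J_r$ be the set of elements of $J$ that realise the restriction of $r$ to $v$. Since $r$ makes $v$ and $w$ independent over $Y$, for each $y\in J_r$ the type $r(y,w)$ is a nonforking extension of $s$. By (R2), the events $yc\models r$, for $y\in J_r$, are independent and have probability at least $\gamma$. Hence, except with probability $\gamma^{-k-2t}\exp(-\gamma n_0/8)$, for every $r$ with $|J_r|\geq n_0$ at least $\gamma|J_r|/2$ of these events occur.

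This implies (G2). Given $p$, realise it by some $y^*\notin\crd(Y\vee c)$ and put $r=\tp(y^*c/Y)$. Any $y$ with $yc\models r$ has the same type as $y^*$ over $Y\vee c$, by Corollary \ref{CorStrong}, and so realises $p$.

Indexing coordinates by their times of creation, there are at most $(N^{C_1}+1)^{k+2}$ choices of $Y$, $J$ and $z$. So if $n=C_2^k$ for a large enough constant $C_2$, then with positive probability (G1) and (G2) always hold. Fix such an outcome.

Let $Y$ and $I$ be as in the statement. Some block $J$ for $I$ contains no coordinate of $Y$. The coordinates of $Y$ created before $J$ generate a closed set $Y_0$ containing the base of $I$. Apply (G1) to $Y_0$, and then apply (G2) to the remaining coordinates of $Y$ in order of creation. Each type in $S_I(Y)$ is realised by at least $(\gamma/2)^{2k}n>0$ elements of $J$.
\end{proof}

\begin{theorem}\label{ThmFSP}
Let $M$ be a simple homogeneous binary structure. There is a constant $C$ such that for every $k\geq1$ some substructure $A$ of $M$ of size at most $C^k$ realises all 1-types over all subsets of $A$ of size at most $k$. In particular, $M$ has the finite submodel property.
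\end{theorem}
\begin{proof}
Apply Proposition \ref{PropRich} with $t(k+1)$ in place of $k$, and let $A$ be the set of real elements of $X$. Each of them lies in a closed subset of $X$ with at most $t$ coordinates, and such a set has boundedly many real elements. This bounds $|A|$, and we may assume $A\subseteq M$.

Let $B\subseteq A$ have size at most $k$ and let $a$ be a real element. List $\crd(a)\setminus\crd(B)$ as $y_1,\ldots,y_r$, each after those below it. If $y_1,\ldots,y_{i-1}\in\crd(X)$, then Proposition \ref{PropRich} gives an automorphism over $\acl(By_1\ldots y_{i-1})$ that moves $y_i$ into $\crd(X)$. After $r$ such moves, $a$ lies in $A$. By quantifier elimination and a back-and-forth argument, $A$ satisfies the sentences of $\Th(M)$ of quantifier depth at most $k+1$.
\end{proof}

\begin{remark}
The exponential bound is best possible for every unstable $M$. Some atomic formula then has the independence property, so $A$ contains a set of size $k$ over which there are at least $2^k$ types.
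\end{remark}

\section{Envelopes}\label{SecEnvelopes}

We now construct the members of the family attached to $M$. The model for this section is shrinking in Lachlan's theory \cite{La84,KL}.

\begin{definition}\label{DefEnvelope}
A component $I$ is \emph{pure} if $|S_I(X)|=1$ for every closed $X$ containing its base. A \emph{dimension function} assigns to each pure component $I$ a value $d(I)\in\{1,2,\ldots,\infty\}$ that depends only on the orbit of $I$. A set $X$ is \emph{$d$-admissible} if $|I\cap\crd(X)|\leq d(I)$ for every pure $I$. The \emph{envelope} $M(d)$ is the Fra\"iss\'e limit of the finite $d$-admissible substructures of $M$. (We disregard it if it is empty.)
\end{definition}

Note that $I$ is impure iff there are a finite real set $C$ and $y,y'\in I\setminus\crd(C)$ with $y\not\equiv_Cy'$. Indeed, if $y,y'\notin\crd(X)$ have different types over $X$, take for $C$ a representative of a parameter that separates them, chosen independent from $yy'$ over $X$. For the converse, join $C$ to the base of $I$.

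\begin{proposition}\label{PropEnvelope}
For every dimension function $d$, the envelope $M(d)$ exists and is simple.
\end{proposition}
\begin{proof}
For existence, it suffices to show that if $X\subseteq X_1\cap X_2$ and these three closed sets are admissible, then $X_1\vee gX_2$ is admissible for some automorphism $g$ over $X$. We use induction on $|\crd(X_2)\setminus\crd(X)|$. Take a minimal $y\in\crd(X_2)\setminus\crd(X)$, with component $I$. If $I$ is pure and meets $\crd(X_1)\setminus\crd(X)$, let $y'$ be a common element. Then $y'\equiv_Xy$ by purity. Otherwise, choose $y'\equiv_Xy$ independent from $X_1$ over $X$. In either case $X_1\vee y'$ is admissible. Move $y$ to $y'$ over $X$, and apply the induction hypothesis to $X\vee y'$, $X_1\vee y'$ and the image of $X_2$.

Regard $E=M(d)$ as a substructure of $M$, and let $P$ be the set of coordinates of elements of $E$. Then $|I\cap P|\leq d(I)$ for pure $I$. Call $I$ \emph{bounded} if it is pure and $d(I)<\infty$. For finite $B\subseteq E$, let $\cl(B)$ be the least closed set containing $B$ such that $I\cap P\subseteq\crd(\cl(B))$ for every bounded $I$ with base in $\cl(B)$. It exists because we can add the required coordinates one level at a time, finitely many at each level.

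\begin{claim}
If $B\subseteq D$ are finite subsets of $E$, $a\in E$, and $a\ind_{\cl(B)}D$ in $M$, then in $E$ the type of $a$ over $D$ does not divide over $B$.
\end{claim}
\begin{proof}
Suppose that it does. Then there are $m\geq|D|$ and $g_i\in\aut(E/B)$ ($i<\omega$) such that no $m$ of the types $\tp(g_ia/g_iD)$ have a common realisation in $E$. Extend the $g_i$ to the monster model of $M$. They preserve $W=\cl(B)$ setwise, so $g_ia\ind_Wg_iD$. We may assume that all the $g_ia$ have the same type over $W$. By Corollary \ref{CorSunflower}, some $m$ of the types $\tp(g_ia/W\vee g_iD)$ have a common realisation $a^*$ with $a^*\ind_WD^*$, where $D^*$ is the union of the corresponding sets $g_iD$.

We check that $a^*D^*$ is admissible. Let $I$ be bounded. If its base lies in $W$, then $I\cap\crd(g_ia)\subseteq\crd(W)$. Since $a^*\equiv_Wg_ia$, it follows that $I\cap\crd(a^*)=I\cap\crd(g_ia)$, and so $I\cap\crd(a^*D^*)\subseteq P$. If the base does not lie in $W$, then by independence $I$ meets at most one of $\crd(a^*)$ and $\crd(D^*)$, and both $a^*$ and $D^*$ are admissible.

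By the homogeneity of $E$, the type $\tp(a^*/D^*)$ is realised in $E$, a contradiction.
\end{proof}

By the Claim and Observation \ref{ObsLattice}, the set $\crd(a)\cap\crd(\cl(B_j))$ grows at every step of a dividing chain in $E$. So these chains have length at most $t$, and $E$ is simple.
\end{proof}

\section{Finite Quotients}\label{SecQuotients}

Finite dimensions can be arbitrarily large, so we need bounds that are uniform in $M$. We obtain them by applying Theorem \ref{ThmLS} to the finite sets of strong types. Our main result in this section is:

\begin{theorem}\label{ThmAxioms}
There is a recursive set of sentences $\Sigma_L$, found effectively from $L$, whose countable models are precisely the simple homogeneous $L$-structures.
\end{theorem}

Homogeneity itself is recursively axiomatised. For each finite structure $A$ and one-point extension $A'$, we say that if $A'$ embeds then every embedding of $A$ extends to $A'$.

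\subsection{Uniform stability}

\begin{lemma}\label{LemComputable}
From a finite binary language $L'$ one can compute a bound on the length of half-graphs for quantifier-free formulas in two variables in finite homogeneous $L'$-structures.
\end{lemma}
\begin{proof}
Add two unary symbols $U_1,U_2$ to $L'$, and let $s$ be the number of quantifier-free 2-types in the new language. For a structure $F$ in this language, let $\lambda(F)$ be the greatest length of a half-graph for a quantifier-free formula in two variables.

Suppose that $F$ is a finite homogeneous structure of least size with $\lambda(F)\geq n$. We claim that $\lambda(F)<s^2n+2$. Otherwise, fix $b\in F$ and a longest half-graph, and discard the at most two pairs $a_ib_i$ that contain $b$. Among the rest there are $n$ pairs with all the $a_i$ in one orbit $O_1$ of $\aut(F/b)$ and all the $b_i$ in one orbit $O_2$. On $O_1\cup O_2$, keep the relations of $L'$ and interpret $U_j$ as $O_j$. This is a smaller homogeneous structure with $\lambda\geq n$, a contradiction.

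The condition $n\leq\lambda<s^2n+2$ is first-order, and homogeneous structures satisfying it are stable. By Theorem \ref{ThmLS}, for large $n$ it is inconsistent with the homogeneity axioms. We find such an $n$ by enumerating proofs, and it is the required bound.
\end{proof}

\begin{lemma}\label{LemQuotient}
There is a number $\rho(m)$, computable from $L$ and $m$, such that the following hold whenever $M$ is a simple homogeneous $L$-structure and $B\subseteq M$ has size at most $m$.
\begin{enumerate}
\item Let $F$ be the set of strong types of real $m$-tuples over $B$. Two tuples from $F$ are conjugate over $B$ as soon as their corresponding pairs of entries are.
\item Let $\psi(x,z)$ be a formula over $B$, where $x,z$ are real tuples of length at most $m$. If there are only finitely many distinct sets $\psi(a,M)$, then $\psi$ has no half-graph of length $\rho(m)$.
\end{enumerate}
\end{lemma}
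\begin{proof}
(1) Let $(q_i)_{i\leq n}$ and $(q'_i)_{i\leq n}$ be the two tuples and let $Z=\acl(B)$. Choose $a_i\models q_i$ independent over $Z$. We find $a_i'\models q'_i$, independent over $Z$, with $a'_ia'_j\equiv_Ba_ia_j$ for $i<j$. Suppose that the $a_i'$ with $i<j$ have been found. For each such $i$, take an automorphism $g_i$ over $B$ that sends $(q_i,q_j)$ to $(q_i',q_j')$. Composing with an automorphism over $Z$, we may assume $g_ia_i=a_i'$. The types $\tp(g_ia_j/Za_i')$ are nonforking extensions of $q_j'$, and the Independence Theorem gives a common realisation $a'_j$, independent from the earlier tuples. In the end $(a_i)\equiv_B(a'_i)$ by binarity, which proves (1).

(2) By (1), the finite set $F$, with one relation for each orbit of pairs, is a homogeneous binary structure. The number of relations is at most the number of $2m$-types over $B$, hence at most $t^{9m^2}$. The hypothesis on $\psi$ implies that the truth of $\psi(a,b)$ depends only on the strong types of $a$ and $b$ over $B$. So $\psi$ induces a quantifier-free relation on $F$, and Lemma \ref{LemComputable} applies.
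\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{ThmAxioms}]
Let $\ell=(t+1)^2$. In a homogeneous $L$-structure, consider an element $a$ and finite sets $B_0\subseteq\ldots\subseteq B_\ell$, and put $p_j=\tp(a/B_j)$. Given $i\leq\ell-t-1$, a $B_i$-definable equivalence relation $\varepsilon$ on the structure, and $m\geq\max(1,|B_\ell|)$, consider the following conditions.
\begin{enumerate}
\item[(T1)] If $\psi(x,z)$ is a formula over $B_i$, with $x,z$ of length at most $m$, whose truth depends on $x$ only through the $\varepsilon$-classes of its entries, then $\psi$ has no half-graph of length $\rho(m)$.
\item[(T2)] The type over $B_i$ of an $m$-tuple of $\varepsilon$-classes is determined by the types over $B_i$ of its pairs.
\item[(T3)] Let $i\leq j\leq i+t+1$. If $N(m)$ conjugates of $p_j$ over $B_i$ are all realised in one $\varepsilon$-class, then some $m$ of them have a common realisation.
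\end{enumerate}
Formulas and types of real tuples may be taken quantifier-free, so each condition is first-order, and there are finitely many choices of $(i,\varepsilon)$. Let $\Sigma_L$ consist of the homogeneity axioms and, for each $m_1$, a sentence saying that for all $a,B_0,\ldots,B_\ell$ with $|B_\ell|\leq m_1$ some $(i,\varepsilon)$ satisfies (T1)--(T3) for all relevant $m\leq m_1$.

Suppose that $M$ is simple. The ranks $\SU(p_j)$ form a nonincreasing sequence in $\{0,\ldots,t\}$, so for some $i$ they are constant for $i\leq j\leq i+t+1$. Let $\varepsilon$ be equality of strong types over $B_i$. Then (T1) and (T2) follow from Lemma \ref{LemQuotient}. The types $p_j$ in (T3) do not fork over $B_i$, so (T3) follows from Corollary \ref{CorSunflower}.

Conversely, suppose that $M\models\Sigma_L$ is countable and not simple. Take a dividing chain of length $\ell$. As there are finitely many choices, a single $(i,\varepsilon)$ satisfies (T1)--(T3) for all $m$. Let $\Omega$ be the set of $\varepsilon$-classes that meet $p_i(M)$. By (T1) and the definability of types for stable formulas, $\Omega$ is stably embedded over $B_i$ and its induced structure is stable. By (T2), this structure is homogeneous in a binary language. It has at most $t$ types of pairs, since the type over $B_i$ of two realisations of $p_i$ is determined by their type over $\varnothing$. It is therefore $\omega$-stable, of $\SU$-rank at most $t$ by Theorem \ref{ThmKoponen}. In $\omega$-categorical $\omega$-stable structures this rank equals Morley rank \cite{CHL}.

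For $i\leq j\leq i+t+1$, let $V_j\subseteq\Omega$ be the nonempty definable set of classes that meet $p_j(M)$. If $j\leq i+t$, then for some $m$ there is an infinite $m$-inconsistent family of conjugates of $p_{j+1}$ over $B_j$. The corresponding conjugates of $V_{j+1}$ are subsets of $V_j$, all of the same Morley rank, and by (T3) no point lies in $N(m)$ of them. Since $V_j$ has finite Morley degree, $V_{j+1}$ has smaller Morley rank than $V_j$. The rank thus drops $t+1$ times, which is impossible.
\end{proof}

\section{The Classification}\label{SecClassification}

We show that a simple homogeneous structure with the same small substructures as $M$ is an envelope of $M$. The classification then follows by compactness.

\subsection{Recognising envelopes}
The first step is to see that impure components cannot be made finite.

\begin{lemma}\label{LemImpure}
Let $B\subseteq M$ be finite, let $\varepsilon$ be an equivalence relation on $M$ given by a quantifier-free formula over $B$, and let $e=a/\varepsilon$ be one of its classes. Suppose that some $y\in\crd(B\vee e)\setminus\crd(B)$ lies in an impure component $I$. Then there is a finite $D$ with $B\subseteq D\subseteq M$ such that every simple homogeneous substructure of $M$ containing a copy of $D$ over $B$ meets infinitely many $\varepsilon$-classes.
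\end{lemma}
\begin{proof}
Let $Z=y^-$. As $I$ is impure, there are a real tuple $u$ and a formula $\varphi$ such that both $\varphi(v,u)$ and $\neg\varphi(v,u)$ are satisfied by elements of $I$ independent from $u$ over $Z$. Take realisations $u_j$ of $\tp(u/Z)$ that are independent over $Z$, and jointly independent from $B$ over $Z$. Since $y\ind_ZB$, the Independence Theorem gives $y_i\equiv_By$ such that $\varphi(y_i,u_j)$ holds iff $i\leq j$.

Let $c$ be a pair representing $y$, and let $\theta(x,w)$ isolate $\tp(ac/B)$. Let $\psi(xw,z)$ be a quantifier-free formula over $B$ saying that $\theta(x,w)$ holds and that the coordinate represented by $w$ satisfies $\varphi(v,z)$. Then $\psi$ has half-graphs of every length. Let $D$ contain $B$ and a half-graph of length $\rho(m)$, where $m\geq\max(3,|B|,|u|)$.

Since $y$ is algebraic over $Be$, as $x$ ranges over one $\varepsilon$-class the pairs $w$ satisfying $\theta(x,w)$ represent only finitely many coordinates. So in a substructure that meets finitely many classes, $\psi$ defines only finitely many sets as $xw$ varies. If that substructure is simple and homogeneous, it cannot contain a copy of $D$ over $B$, by Lemma \ref{LemQuotient}(2).
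\end{proof}

\begin{theorem}\label{ThmLocal}
For every simple homogeneous $L$-structure $M$ there is $k$ such that every simple homogeneous $M'$ with the same substructures of size at most $k$ as $M$ is isomorphic to an envelope of $M$.
\end{theorem}
\begin{proof}
By Theorem \ref{ThmConstraints}, for large $k$ we may regard $M'$ as a substructure of $M$. Closures, coordinates and types are computed in $M$ unless we say otherwise. Call an imaginary \emph{visible} if it has a representative in $M'$.

Let $e$ be a tuple of visible imaginaries and $f$ any tuple of imaginaries. If their representatives have total length at most $k$, then $\tp(f/e)$ has a visible realisation, because $M'$ is homogeneous. Taking for $f$ the list of all conjugates of an element of $\acl(e)$, we see that this element is visible once $k$ is large. We use this only for the following elements, which involve finitely many types, so that one $k$ suffices:
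\begin{enumerate}
\item[(a)] a coordinate of an element of $M'$;
\item[(b)] a component whose base has only visible coordinates;
\item[(c)] a class $e$ of an equivalence relation on $M$ defined over a set $B_0\subseteq M'$ of size at most $t$, when all coordinates of $B_0\vee e$ are visible.
\end{enumerate}
We also take $k\geq t+4$, and at least as large as the sets $D$ given by Lemma \ref{LemImpure} in the finitely many cases, up to conjugacy, with $|B|\leq t$.

Every orbit of components has a visible member. Two visible components in the same orbit have representatives in $M'$ of the same type, so an automorphism of $M'$ takes one to the other. Hence we can define a dimension function $d$ by letting $d(I)$, for a visible pure component $I$, be the number of visible elements of $I$. The component of a visible coordinate is visible, so by (a) every finite subset of $M'$ is $d$-admissible.

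For the converse inclusion of ages, it suffices to show that if $B\subseteq M'$ is finite and $Ba$ is $d$-admissible, then $p=\tp(a/B)$ is realised in $M'$. Its restrictions to fewer than $k$ parameters are realised in $M'$. Apply Lemma \ref{LemBase} \emph{in $M'$} to obtain $B_0\subseteq B$ of size at most $t$. Let $\varepsilon$ be a quantifier-free formula over $B_0$ that defines equality of strong types over $B_0$ \emph{in $M'$}. Since $k\geq t+3$, it defines an equivalence relation on $M$ too. Put $e=a/\varepsilon$. As $M'$ meets only finitely many classes, Lemma \ref{LemImpure} shows that every coordinate in $\crd(B_0\vee e)\setminus\crd(B_0)$ lies in a pure component.

\begin{claim}
After moving $a$ by an automorphism over $\acl(B)$, the class $e$ is visible.
\end{claim}
\begin{proof}
List $\crd(B_0\vee e)\setminus\crd(B)$ as $y_1,\ldots,y_r$, each after those below it. These are coordinates of $a$. Suppose that $y_1,\ldots,y_{i-1}$ are visible, and let $X=\acl(By_1\ldots y_{i-1})$. All coordinates of $X$ are visible, so the component $I$ of $y_i$ is visible by (b). It is pure, and
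\[
|I\cap\crd(X)|<|I\cap\crd(Ba)|\leq d(I).
\]
So there is a visible $y'\in I\setminus\crd(X)$. By purity, an automorphism over $X$ moves $y_i$ to $y'$. After $r$ such moves, $e$ is visible by (c).
\end{proof}

Take $a_0\in M'$ in the class $e$, and let $q$ be the strong type of $a_0$ over $B_0$ in $M'$. For any $b,b'\in B$, the element $a$ satisfies $\varepsilon(x,a_0)$ and $p|B_0bb'$. This involves at most $t+4$ points, so some element of $M'$ does the same. Thus $q\cup p|B_0bb'$ is consistent in $M'$, and by the choice of $B_0$, the type $p$ is realised in $M'$. We conclude that $\age(M')=\age(M(d))$.
\end{proof}

\subsection{Effectivity}
The plan here follows the treatment of the stable case in \cite{KL} and \cite[Chapter 8]{CH}. The decidability of amalgamation for binary languages is an observation of Lachlan.

\begin{proposition}\label{PropEffective}
Given a finite set $\mathcal F$ of finite $L$-structures, one can decide whether the finite structures omitting $\mathcal F$ form the age of a simple homogeneous structure $M$. If they do, one can compute formulas defining the coordinates, the components and the pure components of $M$, and a number $k$ as in Theorem \ref{ThmLocal}.
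\end{proposition}
\begin{proof}
Let $K\geq4$ bound the sizes of the members of $\mathcal F$. It suffices to test amalgamation for one-point extensions $Bb$ and $Bc$. If such a problem has no solution, each of the at most $t$ ways of relating $b$ to $c$, including identifying them, is excluded by at most $K$ points of $B$. So there is a failure with $|B|\leq tK$, and amalgamation is decidable. Assume that it holds. Then the theory of the limit $M$ is decidable, uniformly in $\mathcal F$.

An indiscernible sequence of real tuples over a finite real set $B$ is determined by the type over $B$ of its first two terms. An infinite sequence of a given kind exists iff one of length $K$ does. The conjugates of a type along the sequence are jointly consistent iff the first $K$ of them are. Hence dividing is decidable. We can also decide whether a definable equivalence relation has infinitely many classes, by looking for an indiscernible sequence of inequivalent tuples.

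Consider a dividing chain $a,B_0,\ldots,B_{t+1}$. The inconsistency that witnesses dividing at step $j$ involves copies of at most $K$ elements of $B_{j+1}$. Intersecting every $B_j$ with the set of all these elements, we obtain a dividing chain with $|B_{t+1}|\leq(t+1)K$. By Theorem \ref{ThmKoponen}, $M$ is simple iff it has no dividing chain of length $t+1$. So simplicity is decidable.

Suppose that $M$ is simple. We have $\acl(a)\cap\acl(a')\subseteq\acl(b)$ iff $a\ind_ba'$. So we can compute inclusion between the closed sets represented by pairs, and hence define the coordinates and their bases. Since we can recognise finite equivalence relations, we can decide algebraicity of imaginaries, count their conjugates, and define equality of strong types. This gives the components.

To decide purity, suppose that $y,y'\in I\setminus\crd(C)$ and $y\not\equiv_Cy'$, with $C$ finite and real. Let $c,c'$ be pairs representing $y,y'$. No pair $c''\equiv_Cc$ represents $y'$. There are at most $t^4$ types over $c'$ of pairs $c''\equiv c$ that represent $y'$. Each is inconsistent with $\tp(c/C)$, and each inconsistency involves at most $K$ elements of $C$. So if $I$ is impure, there is a witness with $|C|\leq t^4K$.

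With this information, and the computability of $\rho$, each of the finitely many bounds on $k$ in the proof of Theorem \ref{ThmLocal} is found by a finite search.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{ThmClassification}
For every finite binary language $L$ there are simple homogeneous $L$-structures $M_1,\ldots,M_s$ such that a countable $L$-structure is simple and homogeneous if and only if it is isomorphic to $M_i(d)$ for some $i$ and some dimension function $d$ for $M_i$.

There is an algorithm which, given $L$, outputs for each $M_i$ a finite set of forbidden substructures that determines it, together with definitions of its finitely many orbits of pure components.
\end{theorem}
\begin{proof}
Envelopes are simple and homogeneous by Proposition \ref{PropEnvelope}. For each simple homogeneous $M$, take $k$ as in Theorem \ref{ThmLocal}, and let $\sigma_M$ be the sentence saying that the substructures of size at most $k$ are exactly those of $M$. By Theorem \ref{ThmAxioms}, the set $\Sigma_L\cup\{\neg\sigma_M:M\text{ simple and homogeneous}\}$ has no model. By compactness,
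\[
\Sigma_L\vdash\sigma_{M_1}\vee\ldots\vee\sigma_{M_s}
\]
for some $M_1,\ldots,M_s$. Every simple homogeneous $L$-structure is then an envelope of one of the $M_i$.

By Theorem \ref{ThmConstraints} and Proposition \ref{PropEffective}, we can enumerate all the simple homogeneous $M$ together with sentences $\sigma_M$. Enumerate the consequences of $\Sigma_L$ at the same time, and stop when a disjunction as above appears.
\end{proof}

Being an $n$-graph is a condition on substructures of size at most 2. So the $M_i$ that are $n$-graphs account for all the simple homogeneous $n$-graphs.

\section{Homogeneous Simple 3-graphs}\label{SecThree}

The stable homogeneous 3-graphs were listed by Lachlan \cite{La86}. We use Section \ref{SecGeneral} to find the unstable simple ones in which all three colours $R,S,T$ occur. The imprimitive homogeneous 3-graphs were classified without any simplicity assumption by Cherlin \cite{Ch}, so we claim no novelty for the structures themselves.

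We say that a union of colours is an equivalence relation if its reflexive closure is one. Let $\Gamma$ be the random graph in the colours $S,T$, let $K_m$ be the $R$-clique of size $m$, and let $G[H]$ be obtained by replacing each vertex of $G$ by a copy of $H$. In the following three Fra\"iss\'e limits, $R$ is an equivalence relation:
\begin{enumerate}
\item $\mathcal B_m$ is generic subject to having at most $m$ classes;
\item $C(\Gamma)$ is generic subject to the classes having size 2 and $S$ being a perfect matching between any two of them;
\item the \emph{semigeneric} 3-graph $\mathcal S$ is generic subject to the parity condition: two points of one class and two points of another span an even number of $S$-edges.
\end{enumerate}
The last is the symmetric analogue of Cherlin's semigeneric digraph.

\begin{observation}\label{ObsSemigeneric}
The 3-graph $\mathcal S$ exists, and is simple and unstable.
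\end{observation}
\begin{proof}
Let $f:U^3\to\mathbb Z/2$ be the characteristic function of the random ternary relation, which has a simple theory. On $U^2$, join distinct points $(u,v),(u',v')$ by $R$ if $u=u'$. Otherwise join them by $S$ or $T$ according as $f(u,v,u')+f(u',v',u)$ is 1 or 0. The parity condition holds, since each value of $f$ is counted twice.

Every one-point extension of a finite subset that respects parity is realised. For a point in a class $u$ that is already represented, choose a new $v$ with suitable values $f(u,v,u')$. For a point in a new class, choose a new $u$ with $f(u,u,u')=0$ and suitable values $f(u',v',u)$. So this structure is the Fra\"iss\'e limit. It is simple because it is interpretable in a simple structure, and unstable because it embeds $\Gamma$.
\end{proof}

\begin{remark}
The structure $\mathcal S$ is missing from the list in \cite{Ar}. The argument there passes through the assertion that the union of two classes is homogeneous, and this fails in $\mathcal S$: each class splits every other class into two halves. The $\mathcal B_m$ are envelopes of $\mathcal B_\omega$, whose classes form a pure component, whereas the classes of $\mathcal S$ form an impure one.
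\end{remark}

\begin{theorem}\label{ThmThree}
Up to a permutation of the colours, the simple unstable homogeneous 3-graphs in which all colours occur are:
\begin{enumerate}
\item the random 3-graph;
\item $K_m[\Gamma]$ and $\Gamma[K_m]$, for $2\leq m\leq\omega$;
\item $\mathcal B_m$, for $2\leq m\leq\omega$;
\item $C(\Gamma)$;
\item $\mathcal S$.
\end{enumerate}
\end{theorem}
\begin{proof}
The structures in (1)--(4) are the simple unstable examples of \cite{Ar}, and (5) is Observation \ref{ObsSemigeneric}. Conversely, let $M$ be as in the statement. If $M$ is primitive, it is random by Theorem \ref{ThmKoponen}. Otherwise one colour is stable, being an equivalence relation or the complement of one. We may assume that it is $R$, and then $S$ and $T$ are both unstable. By \cite{LW}, the only simple unstable homogeneous graph is the random graph. So if $S\vee T$ is an equivalence relation, then $M\cong K_m[\Gamma]$. If $R$ is an equivalence relation and only one colour occurs between any two classes, then $M\cong\Gamma[K_m]$.

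In the remaining situation, homogeneity implies that each vertex has both $S$- and $T$-neighbours in every other class. Also, $R$ is the only nontrivial invariant equivalence relation. The relation $\crd(a)\cap\crd(b)\neq\varnothing$ is stable, as the sets $\crd(a)$ have bounded size, so it contains both of $S,T$ or neither. There are independent points in distinct classes, and therefore any two points in distinct classes are independent.

\begin{case}
There are $m<\omega$ classes. The classes are then the strong types over $\varnothing$, and any two distinct points are independent. By the Independence Theorem and Corollary \ref{CorPairs}, a point can be added to any class with arbitrary colours to finitely many points outside it. So $M\cong\mathcal B_m$.
\end{case}

In the other cases there is only one strong type over $\varnothing$.

\begin{case}
The classes are finite. Suppose $S(a,b)$. By Corollary \ref{CorStrong}, the set of $S$-neighbours of $a$ in the class of $b$ is determined by $b$. It is therefore invariant under $\aut(M/b)$, which is transitive on the rest of the class. It is not the whole class, so it is $\{b\}$. The same holds for $T$. Hence the classes have size 2 and $S$ is a perfect matching between any two. A union of classes is determined by the graph on a transversal, and every finite $S,T$-graph occurs by the Independence Theorem. So $M\cong C(\Gamma)$.
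\end{case}

\begin{case}
There are infinitely many infinite classes. We determine the ways of adding a point $x$ to a finite set $B$, using Corollary \ref{CorPairs}.

Suppose first that $x$ is to lie in a new class, and use the base $\acl(\varnothing)$. If $b,b'$ lie in different classes, all four patterns of colours from $x$ to $b,b'$ occur by the Independence Theorem. They also occur if $b,b'$ lie in the same class, because by independence a point has infinitely many neighbours of each colour in every other class. So every colouring is allowed.

Now suppose that $x$ is to lie in a class $Y$ that meets $B$, and let $Z$ be the algebraic closure of the imaginary $Y$. The stabiliser of $Y$ is 2-transitive on $Y$. So all points of $Y$ have the same type $q$ over $Z$, and any two are independent over $Z$. Distinct $b,b'\in B$ are independent over $Z$, and so impose no condition, unless they lie in one class $Y'\neq Y$. In that case let $Z'$ be the algebraic closure of the imaginary $Y'$, so that $(Z\vee b)\cap(Z\vee b')=Z\vee Z'$. By Lemma \ref{LemUnique}, $S_q(Z\vee b)$ has exactly two elements, one for each colour. Hence $S_q(Z\vee Z')$ has one or two elements, and the number does not depend on $Y,Y'$.

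If it has one, all four patterns on $b,b'$ occur by Proposition \ref{PropGlue}, and $M\cong\mathcal B_\omega$. If it has two, the restriction map $S_q(Z\vee b)\to S_q(Z\vee Z')$ is a bijection. So $Y$ splits into two infinite halves, and each point of $Y'$ is joined to one half by $S$ and to the other by $T$. The parity condition follows, and both of the patterns on $b,b'$ that it permits occur. So $M\cong\mathcal S$.
\end{case}
This exhausts the cases.
\end{proof}

\end{document}
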